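# Exceptional surgeries have denominator at most two, for all but finitely many knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that only finitely many hyperbolic knots in S³ admit a non-hyperbolic p/q-surgery with |q| ≥ 3. The bound |q| ≤ 2 is sharp, and the best previous bound outside a finite set of knots was |q| ≤ 5. The main step is a universal volume inequality for pairs of Dehn fillings at distance at least 3, proved by a maximum principle on the character variety.

## 1. Introduction

Let K ⊂ S³ be a hyperbolic knot. A slope p/q is *exceptional* if the surgered manifold K(p/q) is not hyperbolic. A long-standing conjecture of Gordon says that every exceptional slope has |q| ≤ 2; see [Ki, Problem 1.77] and, for a recent account, [I]. The 37/2-surgery on the (−2,3,7)-pretzel knot shows that this would be sharp.

**Previous results.** The conjecture holds when K(p/q) is reducible [GL1], is toroidal [GL3], or has finite fundamental group [CGLS, BZ]. It also holds for special families. For example, Ichihara and Masai [IM] classified all exceptional surgeries on alternating knots. The open case is that of Seifert fibered spaces over S² with three exceptional fibers. There the best general bounds are:

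- |q| ≤ 8 for every hyperbolic knot (Lackenby–Meyerhoff [LM]);
- |q| ≤ 5 for all but finitely many hyperbolic knots (Agol [A]).

**New results.** We lower Agol's bound to the optimal value.

**Theorem A.** *Only finitely many hyperbolic knots in S³ have an exceptional slope p/q with |q| ≥ 3.*

Call a closed orientable 3-manifold *non-Haken* if it is irreducible and contains no two-sided incompressible surface of positive genus. Thus S³ is non-Haken. Write Δ(·,·) for the distance between slopes, ‖·‖ for simplicial volume, and v₃ for the volume of the regular ideal tetrahedron.

**Theorem B.** *There is a universal constant C with the following property. Let N be an orientable one-cusped hyperbolic 3-manifold of finite volume. Let μ, σ be slopes with Δ(μ,σ) ≥ 3 such that N(μ) and N(σ) are non-Haken. Then*

$$\operatorname{vol}(N)\le v_3\max\{\|N(\mu)\|,\|N(\sigma)\|\}+C .$$

No hypothesis is made on the lengths of the slopes. The following consequence was proved by Cooper and Lackenby [CL] for |q| > 22, without the non-Haken hypothesis.

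**Theorem C.** *For each non-Haken manifold M, there are only finitely many pairs (K, p/q) with K hyperbolic, |q| ≥ 3 and K(p/q) ≅ M.*

Theorem A falls short of the full conjecture: we do not show that its finite set is empty. We also do not compute C.

**Method.** We follow the strategy of [IM]. They show that every potential counterexample is obtained by filling one of finitely many parent links, and then rule out the parents. Their finite list comes from Lackenby's bound on the twist number of an alternating diagram. For arbitrary knots, Theorem B (§2) replaces that bound. A topological argument (§§3–4) replaces their computer search.

Passing to geometric limits follows [A]. The volume function was combined with Culler–Shalen theory by Dunfield [D], and its extrema were studied by Guilloux and Marché [GM]. The bigon count in §3 adapts an argument of Wu [W2] for reducing spheres.

All manifolds are orientable, and a cusped manifold is identified with its compact core.

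## 2. Proof of Theorem B

### 2.1 Quoted results

Put Δ = Δ(μ,σ) and Λ = H₁(∂N). Regard slopes as primitive elements of Λ. Let X₀ be a curve of SL₂(ℂ)-characters containing a lift of the holonomy, and let X̃₀ be its smooth projective model.

For 0 ≠ α ∈ Λ, the function f_α = tr²(α) − 4 is nonconstant on X̃₀ [CGLS, Proposition 1.1.1]. Let Z_x(f) be the order of the zero of f at x, with Z_x(f) = 0 if f does not vanish there. We use three results of [CGLS], in which r is a slope.

**(CS1)** (Theorem 2.0.3.) Suppose b₁(N) = 1 and r is a boundary slope. Then either N(r) is Haken or reducible, or N contains a closed surface that is incompressible in N(s) whenever Δ(r,s) > 1.

**(CS2)** (Proposition 1.3.9.) If f_r is finite at an ideal point where some f_α has a pole, then r is a boundary slope.

**(CS3)** (Propositions 1.5.2 and 1.6.1.) Suppose r is not a boundary slope and Z_x(f_r) > Z_x(f_δ) for some 0 ≠ δ ∈ Λ. If x is ideal, then N(r) contains a closed incompressible surface. Otherwise x gives the character of a representation ρ with ρ(r) = ±I.

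Our hypotheses give b₁(N) = 1. By (CS1), neither μ nor σ is a boundary slope.

Pass to a finite branched cover Ȳ → X̃₀ on which the peripheral eigenvalues are meromorphic. Let h_α be the square of the eigenvalue of α on a common eigenline. Then

$$h_{\alpha+\alpha'}=h_\alpha h_{\alpha'},\qquad f_\alpha=(h_\alpha-1)^2/h_\alpha .$$

Let Y ⊂ Ȳ be the set where all h_α are finite and nonzero. We obtain a nonconstant holomorphic map

$$h:Y\to\mathbb T=\operatorname{Hom}(\Lambda,\mathbb C^*).$$

By (CS2), each of h_μ and h_σ tends to 0 or ∞ at every puncture of Y.

We also regard h_α and f_α as functions on 𝕋, and pull functions back to Y without change of notation. On 𝕋 use the local coordinates

$$z_1=\log h_\mu=x_1+i\theta_1,\qquad z_2=\log h_\sigma=x_2+i\theta_2 .$$

The vector x = (x₁,x₂) and the forms dz₁, dz₂ are globally defined.

The signed volume of a representation has the following standard properties; see [CCGLS, §4.5], [D, §2] and [F].

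**(V1)** It is a continuous function on X₀. It is at most vol(N), with equality at the holonomy.

**(V2)** (Hodgson's formula.) Off a finite set, its pullback V to Y satisfies

$$dV=\kappa\,(x_1\,d\theta_2-x_2\,d\theta_1),\qquad \kappa=\pm 1/(2\Delta).$$

**(V3)** If ρ(r) = ±I, then the volume of ρ equals that of the induced representation π₁N(r) → PSL₂(ℂ). It is therefore at most v₃‖N(r)‖.

The form in (V2) is smooth and closed on all of Y. So V extends smoothly to Y, and V ≤ vol(N).

Call y ∈ Y a *jump point* if Z_y(f_r) > Z_y(f_δ) for some r ∈ {μ,σ} and some 0 ≠ δ ∈ Λ. By (CS3) and (V3),

$$V(y)\le v_3\max\{\|N(\mu)\|,\|N(\sigma)\|\}\quad\text{at every jump point }y. \tag{1}$$

Our task is to find a jump point where V is within a universal constant of vol(N).

### 2.2 An auxiliary function

Let L_α be the length of α on the cusp torus scaled to area 1. Then L_αL_{α'} ≥ Δ(α,α').

If L_r ≥ 7.515, then N(r) is hyperbolic and vol N(r) ≥ vol(N) − 0.329 [HK, Corollary 6.7]. So we may assume L_μ, L_σ < 8, and hence Δ < 64.

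Extend σ to a basis γ, σ of Λ such that

$$\Delta\gamma=\mu+k\sigma,\qquad |k|\le\Delta/2 .$$

Since k and Δ are coprime and Δ ≥ 3, we have 2|k| ≤ Δ − 1. Also 2 ≤ Δ − 1. So x_γ = log|h_γ| = (x₁ + kx₂)/Δ satisfies

$$|x_1|+|x_2|-2|x_\gamma|\ \ge\ |x|/\Delta . \tag{2}$$

This is where the hypothesis Δ ≥ 3 is essential.

There are finitely many possibilities for (Δ,k,κ). The constants implied below by ≲, ≳, ≍ and, in §2.3, by O(·) depend only on these data, so they are universal. Define

$$F=\frac{f_\gamma^2}{f_\mu f_\sigma},\qquad w=\sqrt{1+|x|^2},\qquad c=\frac1{2\Delta},\qquad \psi=\log|F|+cw .$$

Let y₀ ∈ Y lie over the holonomy character. As y → y₀, ratios of peripheral complex lengths tend to ratios of cusp translations. Since L_γ ≥ 1/L_σ > 1/8,

$$|F(y_0)|=\frac{L_\gamma^4}{L_\mu^2L_\sigma^2}\ge 8^{-8},\qquad\text{so}\qquad e^{-\psi(y_0)/16}\le 3. \tag{3}$$

On 𝕋 put d_α = min(1, |h_α − 1|). Write d₁ = d_μ and d₂ = d_σ, and let m = min(d₁,d₂) and m′ = max(d₁,d₂). We have |f_α| ≍ d_α² exp|log|h_α||. Together with (2), this gives

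$$e^{-\psi}\ \gtrsim\ (mm')^2\,d_\gamma^{-4}\,e^{cw}. \tag{4}$$

Let Ω ⊂ 𝕋 be the set where f_μf_σf_γ ≠ 0 and e^{−ψ/16} ≤ 4. On Ω, inequality (4) yields

$$e^{-\psi}\gtrsim m^4,\qquad w\lesssim 1+|\log m|,\qquad d_\gamma\gtrsim (mm')^{1/2}. \tag{5}$$

Next we correct V so that it becomes harmonic near the points where h_μ = h_σ = 1. Fix a smooth cutoff χ equal to 1 near [0,1/4] and to 0 on [1/2,∞). Taking θ₁ to be the principal argument, put

$$g=\kappa\,\chi(d_1)\chi(d_2)\,x_2\theta_1,\qquad U=V+g .$$

The function g is smooth and compactly supported on 𝕋. It vanishes wherever h_μ = 1 or h_σ = 1.

For a tangent vector ξ = (ξ₁,ξ₂) ∈ ℂ² to 𝕋, define

$$\omega(\xi)=\frac{\kappa}{2i}(x_1\xi_2-x_2\xi_1)+\partial g(\xi),\qquad 
\ell(\xi)=\frac\kappa2\operatorname{Im}(\bar\xi_1\xi_2)+\partial\bar\partial g(\xi),$$

where ∂∂̄g(ξ) is the Levi form. If ζ is a local coordinate on Y and z′ = dz/dζ, then (V2) gives

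$$U_\zeta=\omega(z'),\qquad U_{\zeta\bar\zeta}=\ell(z').$$

Where m′ ≤ 1/4, using principal logarithms, direct calculation gives

$$\omega(\xi)=\frac{\kappa}{2i}z_1\xi_2,\qquad \ell=0,\qquad dU=\kappa\operatorname{Im}(z_1\,dz_2). \tag{6}$$

For a constant R ≥ 1, to be chosen, we will maximize

$$\Phi=U-Re^{-\psi/16}$$

on Y. Put λ = (R/16)e^{−ψ/16}. Define a linear form β and a Hermitian form H by

$$\beta(\xi)=\omega(\xi)+\lambda\,\partial\psi(\xi),\qquad
H(\xi)=\ell(\xi)+\lambda\,\partial\bar\partial\psi(\xi)-\frac{\lambda}{16}|\partial\psi(\xi)|^2 .$$

Wherever f_μf_σf_γ ≠ 0, we have

$$\Phi_\zeta=\beta(z'),\qquad \Phi_{\zeta\bar\zeta}=H(z').$$

### 2.3 The key estimate

**Lemma 2.1.** *If R exceeds a universal constant, then at every point of Ω the form H is positive definite on ker β.*

*Proof.* Let |ξ| = 1 and β(ξ) = 0. Then |∂ψ(ξ)| = |ω(ξ)|/λ. By (5), λ ≳ Rm^{1/4}. We claim that

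$$|\omega(\xi)|+|\ell(\xi)|\ \lesssim\ w^2m^{1/2}. \tag{7}$$

We always have |ω(ξ)| ≲ w and |ℓ(ξ)| ≲ 1. So we may assume m < 1/4. Choose j with d_j = m.

We have d log f_α = t_α d log h_α, where t_α = (h_α+1)/(h_α−1). Here |t_α| ≤ 3/d_α always, and |t_α| ≥ 1/d_α when d_α < 1. Isolating the ξ_j term of ∂ log|F|(ξ) gives

$$\frac{|\xi_j|}{m}\ \lesssim\ |\partial\psi(\xi)|+\frac1{m'}+\frac1{d_\gamma}+1\ \lesssim\ wm^{-1/4}+(mm')^{-1/2},$$

where the second step uses (5). Hence

$$|\xi_j|\lesssim w\,(m/m')^{1/2}. \tag{8}$$

Suppose m′ > 1/4. Then |ξ_j| ≲ wm^{1/2} and |x_j| ≲ m. The function g has bounded derivatives of each order and vanishes on {z_j = 0}, so its derivatives in the other variable are O(m). Therefore |ω(ξ)| + |ℓ(ξ)| ≲ m + w|ξ_j|, which gives (7).

Suppose m′ ≤ 1/4. By (6), ℓ = 0 and |ω(ξ)| ≲ d₁|ξ₂|. If j = 1, this is at most m. If j = 2, it is ≲ w(mm′)^{1/2} by (8). This proves (7).

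Since log|F| is pluriharmonic, ∂∂̄ψ(ξ) = c ∂∂̄w(ξ) ≥ c/(4w³). Consequently

$$\frac{w^3H(\xi)}{\lambda}\ \ge\ \frac c4-\frac{w^3|\ell(\xi)|}{\lambda}-\frac{w^3|\omega(\xi)|^2}{16\lambda^2}
\ \ge\ \frac c4-O\!\Big(\frac{w^5m^{1/4}}{R}\Big)-O\!\Big(\frac{w^7m^{1/2}}{R^2}\Big).$$

By (5), w⁵m^{1/4} and w⁷m^{1/2} are bounded on Ω. So the right side is positive for large R. ∎

### 2.4 The maximum principle

Fix a universal R ≥ sup|g| for which Lemma 2.1 holds. Since F is meromorphic, Φ is a continuous function Y → [−∞,∞). It equals U at the poles of F and −∞ at the zeros of F.

At each puncture of Y we have m, m′ → 1 and w → ∞. By (4) and (V1), Φ → −∞ there. So Φ attains its maximum at some y\* ∈ Y.

By (3), and since g(y₀) = 0,

$$\Phi(y^*)\ge\Phi(y_0)\ge \operatorname{vol}(N)-3R . \tag{9}$$

Since U ≤ vol(N) + R, it follows that e^{−ψ(y\*)/16} ≤ 4.

We claim that y\* is a jump point. Suppose not. A pole of F in Y is a jump point, so F(y\*) is finite and nonzero. Take a coordinate ζ centered at y\*.

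*Case 1: f_μf_σ does not vanish at y\*.* Then h(y\*) ∈ Ω. By Lemma 2.1, there is B > 0 such that H + B|β|² is positive definite at h(y\*), and hence nearby. Then

$$(e^{B\Phi})_{\zeta\bar\zeta}=Be^{B\Phi}\big(H(z')+B|\beta(z')|^2\big)\ge0$$

near y\*, with strict inequality wherever z′ ≠ 0. So e^{BΦ} is a nonconstant subharmonic function with an interior maximum, which is impossible.

*Case 2: f_μf_σ vanishes at y\*.* Since y\* is not a jump point, every f_δ vanishes there. So z₁ and z₂ are holomorphic functions vanishing at ζ = 0. Let n be the smaller of their orders.

By (6), U − U(y\*) is harmonic and is O(|ζ|^{2n}). The function u = log|F| − log|F(y\*)| is also harmonic. Put

$$s=\psi-\psi(y^*)=u+\tfrac c2|x|^2+O(|\zeta|^{4n}).$$

Then

$$\Phi-\Phi(y^*)=U-U(y^*)+\lambda(y^*)\,s+O(s^2).$$

If u vanishes to order less than 2n, its leading term dominates and takes positive values. Otherwise s² = O(|ζ|^{4n}). In that case the mean of Φ − Φ(y\*) over a small circle |ζ| = ε is a positive multiple of ε^{2n}, plus higher-order terms. Either way, y\* is not a maximum.

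So y\* is a jump point. In particular g(y\*) = 0, and (9) gives V(y\*) ≥ vol(N) − 3R. Together with (1), this proves Theorem B with C = 3R. ∎

## 3. Two annuli with disjoint boundaries

**Proposition 3.1.** *Let P be hyperbolic with boundary tori T₀, …, Tₙ, where n ≥ 2. Let μ, σ be slopes on T₀ such that P(μ) and P(σ) are irreducible and ∂-irreducible. Suppose that:*

- *P(μ) contains an essential annulus A joining T₁ to T₂;*
- *P(σ) contains an essential annulus B with both boundary curves on a single T_j;*
- *∂A ∩ ∂B = ∅.*

*Then Δ(μ,σ) ≤ 2.*

*Proof.* Suppose Δ = Δ(μ,σ) ≥ 3. Let K ⊂ P(μ) and J ⊂ P(σ) be the cores of the filling tori. Among essential annuli with the given boundaries, choose A and B to minimize a = |A ∩ K| and b = |B ∩ J|. Both numbers are positive because P is hyperbolic.

The punctured annuli A ∩ P and B ∩ P are incompressible and ∂-incompressible. Isotope them so that their boundaries meet minimally and every arc and circle of intersection is essential in both.

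Form the usual intersection graphs G_A ⊂ A and G_B ⊂ B. Their vertices are the points of A ∩ K and B ∩ J, numbered in order along the cores. Their edges are the arcs of intersection. No edge meets ∂A or ∂B. Each edge end is labelled by the corresponding vertex of the other graph. Thus the labels 1, …, b appear cyclically Δ times around each vertex of G_A.

An edge is *positive* if it joins intersection points of the same sign, and *negative* otherwise. We use the following standard facts, recorded in [GW2, Lemmas 2.1 and 2.3]. They require only that P is hyperbolic and that the intersections are essential; see [G, §2] and [HM, Proposition 5.1].

- **(G1)** An edge is positive in one graph exactly when it is negative in the other. In particular, the two labels of a positive edge differ.
- **(G2)** No two edges are parallel in both graphs.
- **(G3)** A family of a consecutive parallel negative edges of G_B forms disjoint essential cycles in A.
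- **(G4)** If a vertex of G_A has more than b negative edge ends, then G_B contains a Scharlemann cycle.

A Scharlemann cycle in G_B would let us tube A along an arc of K and compress along the cycle's face. This gives an annulus with the same boundary and two fewer intersections with K. It is essential because it joins T₁ to T₂, contrary to minimality. So by (G4),

$$\text{every vertex of }G_A\text{ has at least }2b\text{ positive edge ends.} \tag{10}$$

By (G1), it follows that b ≥ 2.

**Step 1: for each label x, two positive edges of G_A carrying the label x are parallel.**

View A as a plane with one puncture p. Consider the subgraph of positive edges, and choose a component that has no other component in its bounded faces. Let D be the union of this component with its bounded faces. All negative edges at its vertices lie outside D.

The set D is a tree of discs and edges joined at cut vertices. By (10), the leaves of this tree are discs. If D is a single disc, put D₀ = D. Otherwise there are at least two leaves, and we let D₀ be one that misses p. It contains just one cut vertex of D.

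Suppose D₀ has u interior vertices and v boundary vertices, and contains e edges carrying the label x. Each interior vertex contributes at least three such edges. At a boundary vertex other than the cut vertex, the positive ends are consecutive and lie in D₀. By (10), such a vertex contributes at least two. Hence

$$e\ge 3u+2v-2+\delta,$$

where δ = 2 if p ∈ D₀, and δ = 0 otherwise.

Form a graph on the sphere from these e edges, all u + v vertices, and a new vertex outside D₀ joined once to each boundary vertex. It is not a single edge, since ∂D₀ is not a trivial loop. So no face at the new vertex is a monogon or bigon.

If there were also no monogon or bigon face in D₀ ∖ {p}, Euler's formula would give e + v ≤ 3(u+v+1) − 6 + δ. This contradicts the displayed inequality. Monogons are excluded because the arcs are essential. So there is a bigon, which proves Step 1.

Let e₁, …, e_k be all the edges of G_A in this bigon, in order. Only e₁ and e_k carry x. The labels increase along one end of the family and decrease along the other.

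The two occurrences of x lie at opposite ends. Otherwise k ≥ b + 1, and x would also occur at the other end of an intermediate edge. So k ≤ b, and the labels at one end are those at the other in reverse order. By (G1), k is even.

The middle two edges therefore both have labels y, y+1 for some y. Such a pair is called an *S-cycle*.

**Step 2: b = 2.**

Suppose b ≥ 3. Cone the two corners of the bigon of an S-cycle to J. This gives a Möbius band in P(σ) that contains the arc of J from y to y+1. It meets B exactly in its boundary, a curve Γ through the vertices y and y+1. The curve Γ is essential in B, since P(σ) contains no projective plane.

Attach to the band either of the two subannuli of B cut off by Γ. Suppose this subannulus has r vertices in its interior. We obtain a properly embedded Möbius band which, after a perturbation, meets J in at most r + 1 points.

The frontier of its regular neighborhood is an annulus with boundary isotopic to ∂B. It is essential, since P(σ) is ∂-irreducible and in particular is not a solid torus. So 2(r+1) ≥ b. The two values of r sum to b − 2. Therefore b is even, and

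$$\Gamma\text{ has exactly }b/2-1\text{ vertices on each side.} \tag{11}$$

Suppose k ≥ 4. The three middle bigons give a larger Möbius band, which again meets J in one arc. Its boundary Γ′ is an essential curve in B through the vertices y−1 and y+2, disjoint from Γ. The side of Γ′ away from Γ has at most b/2 − 3 vertices. Attaching that side gives an essential annulus meeting J at most b − 4 times, a contradiction.

So k = 2, and every label belongs to an S-cycle. Since b ≥ 4, two S-cycles have disjoint label pairs. Their curves in B are disjoint and essential, so they cannot both satisfy (11). This proves Step 2.

**Step 3: b = 2 is impossible.**

By (10), G_A has at least 2a positive edges. In G_B they are negative and join the two vertices. Such edges form at most two parallel families in an annulus. So one family contains a consecutive edges e₁, …, e_a.

After renumbering, e_y has labels y and y + d modulo a. By (G3), these edges form t = gcd(a,d) disjoint essential cycles C₁, …, C_t in A. Here C_s consists of the e_y with y ≡ s mod t.

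Suppose t ≥ 2. Take the bigons of G_B between e_y and e_{y+1} for y ≡ 1 mod t, and cone their corners to K. They form an annulus with boundary C₁ ∪ C₂. Its interior misses A, and it contains a/t arcs of K.

Substitute this annulus for the part of A between C₁ and C₂. Perturb each of the a/t arcs to at most one transverse point. The resulting annulus has the same boundary as A and meets K at most a − a/t times, a contradiction.

So t = 1. Then all vertices of G_A have the same sign, and all Δa ≥ 3a edges are negative in G_B. Some family therefore has a + 1 consecutive edges, which we rename e₁, …, e_{a+1}.

By the preceding argument, e₁, …, e_a form a single essential cycle through all vertices of G_A. So do e₂, …, e_{a+1}. The two cycles share the path formed by e₂, …, e_a, which is a single vertex if a = 1. Hence e₁ and e_{a+1} cobound a disc in A with no vertices inside. They are parallel in both graphs, contradicting (G2). ∎

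## 4. Ruling out the parents

**Proposition 4.1.** *Let K_i be infinitely many distinct hyperbolic knots of bounded volume, and let M_i = K_i(p_i/q_i) with |q_i| ≥ 3. Then, along a subsequence, the M_i are hyperbolic and the lengths of their shortest geodesics tend to zero.*

We use the following known distance bounds. Let Q be hyperbolic with at least two boundary tori, and let r, s be slopes on one of them.

- **(D1)** If Q(r) is ∂-reducible and Q(s) is not hyperbolic, then Δ(r,s) ≤ 2. This combines [S], [W1], [GW1] and [GL5], which treat the cases where Q(s) contains an essential sphere, disc, annulus or torus.
- **(D2)** If Q(r) is reducible, and Q(s) is reducible or contains an essential annulus, then Δ(r,s) ≤ 2 [GL4, W3].

*Proof.* We pass to subsequences freely. Each M_i is irreducible [GL1], contains no incompressible torus [GL3], and has finite first homology.

Knots are determined by their complements [GL2]. So the Jørgensen–Thurston theorem [T, Chapter 5] gives a hyperbolic parent P with boundary tori T₀, …, Tₙ, where n ≥ 1, with the following property. The exterior of K_i is obtained by filling each T_j, j ≥ 1, along a slope α_j^i, and for fixed j these slopes are pairwise distinct. We may assume that α_j^i converges in the projective line of H₁(T_j;ℝ) to a limit φ_j.

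The meridians of the K_i take finitely many values on T₀. Otherwise Thurston's Dehn surgery theorem would make S³ hyperbolic. So we may assume they all equal one slope μ. For the same reason, P(μ) is not hyperbolic.

If the surgery slopes take infinitely many values on T₀, Thurston's theorem gives the conclusion. So assume they all equal one slope σ. If P(σ) is hyperbolic, we are again done.

It remains to derive a contradiction when Δ(μ,σ) ≥ 3 and neither P(μ) nor P(σ) is hyperbolic.

**An observation.** Let W be irreducible and ∂-irreducible, with torus boundary components and at least two JSJ pieces. Fill each boundary torus along a sequence of distinct slopes, and suppose the resulting closed manifolds contain no incompressible torus.

For large i, the hyperbolic pieces stay hyperbolic and the Seifert fibrations extend over the filling tori. The JSJ tori must compress. So some Seifert piece Z becomes a solid torus.

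The base of Z is planar, and Z is neither a solid torus nor T² × I. So its numbers of boundary tori and exceptional fibers add up to at least 3. A fibered solid torus has at most one exceptional fiber. Hence some torus of Z is filled along slopes at distance 1 from the fiber. These slopes converge projectively to the fiber slope.

**Claim 1.** *Suppose P(μ) is irreducible and ∂-irreducible. Then either P(μ) = T² × I, or, after renumbering, it contains an essential annulus joining T₁ to T₂ with boundary slopes φ₁ and φ₂.*

Suppose P(μ) ≠ T² × I. Consider connected unions W of its JSJ pieces with the following two properties.

1. S³ is obtained from W by filling each boundary torus along a projectively convergent sequence of distinct slopes.
2. If a component of ∂W is a JSJ torus of P(μ) and lies in a Seifert piece of W, then its limit slope is not the fiber slope of that piece.

The manifold P(μ) is such a union. Choose a minimal one, W.

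If W has several pieces, let Z be the piece given by the observation. If W has one piece, put Z = W. In that case Z is Seifert fibered with planar base. A fibration of S³ has at most two exceptional fibers, so the same count applies.

In both cases some filled torus of Z has the fiber as its limit slope. By property 2, every such torus is one of the T_j. If there are two of them, a vertical annulus joining them proves the claim. Suppose there is only one.

Choose a section of Z away from its exceptional fibers. It gives coordinates in ℚ ∪ {∞} for the slopes on each boundary torus, with the fiber at ∞. Let s_i be the sum of the coordinates of the filling slopes and the Seifert invariants of the exceptional fibers. Exactly one term tends to infinity and the others are bounded. So |s_i| → ∞.

If Z = W, then ±s_i is the Euler number of a Seifert fibration of S³. So |s_i| ≤ 1, a contradiction.

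Otherwise the meridian of the filled solid torus has coordinate −s_i. These meridians take infinitely many values and converge to the fiber slope of Z. That slope is not a fiber slope of the adjacent JSJ piece. So removing Z from W preserves properties 1 and 2, contradicting minimality. This proves Claim 1.

**Claim 2.** *Suppose P(σ) is irreducible and ∂-irreducible. Then one of the following holds.*

*(a) P(σ) contains an essential annulus with both boundary curves on one T_j and of slope φ_j.*

*(b) P(σ) has a Seifert fibration whose fiber slope on each T_j differs from φ_j.*

If P(σ) = T² × I, then (b) holds. Otherwise, suppose some Seifert piece contains a torus T_j with fiber slope φ_j. That piece is neither a solid torus nor T² × I. So it contains an essential vertical annulus with both boundary curves on T_j, and (a) holds.

If there is no such piece, the observation shows that P(σ) has only one JSJ piece. Then (b) holds. This proves Claim 2.

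**Conclusion.** By the two claims, each of P(μ) and P(σ) is reducible, is ∂-reducible, or contains an essential annulus. By (D1) and (D2), both are therefore irreducible and ∂-irreducible.

So n ≥ 2, and Claim 1 gives an essential annulus A ⊂ P(μ) joining T₁ to T₂. Either A has slopes φ₁ and φ₂, or P(μ) = T² × I and we may prescribe the slope of A on either torus.

In case (a), we can therefore make the boundaries of the two annuli disjoint. Proposition 3.1 gives Δ(μ,σ) ≤ 2, a contradiction.

In case (b), for large i each of the n ≥ 2 filling cores is an exceptional fiber of M_i. Since M_i contains no incompressible torus, its base is a sphere with at most three cone points. So P(σ) is T² × I, a cable space, or the product of a pair of pants with S¹.

We may assume that the fiber slope f on T₁ differs from the slope of A. Then there are infinitely many slopes on T₁ at distance 1 from f and distance at least 2 from ∂A. Fill T₁ along such a slope. If n = 3, also fill T₃ along a slope at distance 1 from the fiber. Choosing these slopes long, we obtain a hyperbolic manifold Q with boundary T₀ ∪ T₂. By construction, Q(σ) is a solid torus.

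In Q(μ), a regular neighborhood of A ∪ T₁ ∪ T₂ together with the filling torus at T₁ is a cable space containing ∂Q(μ). If the other boundary torus of this cable space is incompressible in Q(μ), it is essential. If it is compressible, Q(μ) is reducible or Seifert fibered. So Q(μ) is not hyperbolic, contradicting (D1). ∎

## 5. Proofs of Theorems A and C

*Proof of Theorem A.* Suppose K(p/q) is not hyperbolic and |q| ≥ 3. Then K(p/q) is irreducible [GL1] and contains no incompressible torus [GL3]. By Perelman's geometrization theorem it is Seifert fibered, so its simplicial volume is zero. It also has finite first homology, so it is non-Haken.

The meridional filling is S³, and its distance from p/q is |q| ≥ 3. Theorem B gives vol(S³ ∖ K) ≤ C. If there were infinitely many such knots, Proposition 4.1 would make some of these surgeries hyperbolic, a contradiction. ∎

*Proof of Theorem C.* By Theorem B, all the knots in question have volume at most v₃‖M‖ + C. If there were infinitely many, Proposition 4.1 would give hyperbolic structures on M with arbitrarily short geodesics, contradicting Mostow rigidity. For each of the finitely many knots, Thurston's Dehn surgery theorem shows in the same way that only finitely many slopes yield M. ∎
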